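\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{clm}[thm]{Claim}

\newcommand{\Nat}{\mathbb{N}}
\newcommand{\Np}{\mathbb{N}_{+}}
\newcommand{\Zset}{\mathbb{Z}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\dl}{\underline{d}}
\newcommand{\code}[1]{\langle #1\rangle}
\newcommand{\GP}{\textsc{Greedy-Per}}

\title{Greedy sum-free sets: undecidability of periodicity,\\ and the possible densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We settle the decision version of a problem of Dickson. A finite set of
positive integers is extended by repeatedly adjoining the least larger integer
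that is not a sum of two earlier terms, and the question is whether the
resulting set is ultimately periodic. We show that this is undecidable
($\Sigma^0_1$-complete), even for sum-free initial sets, and that the period has
no computable bound. The proof embeds systems of equations over sets of numbers,
with addition and Boolean operations, into the residue classes of a single
greedy set.

We also determine all positive densities of greedy sets. They are the fractions
$k/(3k-1)$ and the limit-computable reals in $(0,1/3]$. Every greedy set of
lower density above $1/3$ is ultimately periodic, the constant $1/3$ cannot be
lowered, and some greedy sets have no density.
\end{abstract}

\section{Introduction}

Greedy sum-free sets arise from one of the simplest sieving rules in additive
number theory. We start with a finite nonempty set $A$ of positive integers, the
\emph{seed}. We go through the integers $n>\max A$ in increasing order, and we
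adjoin $n$ unless it is a sum of two (possibly equal) numbers already present.
The resulting infinite set is denoted by $G(A)$. For example,
$G(\{1,4\})=\{1,4,6,9,11,14,\dots\}$ consists of the numbers congruent to $\pm1$
modulo $5$.

An old question, going back to Dickson~\cite{Dic34}, asks whether $G(A)$ is
always ultimately periodic. It appears in the collections of Erd\H{o}s and
Graham~\cite{EG80} and of Guy~\cite{Guy04}, and it is number 341 in Bloom's list
of Erd\H{o}s problems. Finch~\cite{Fin92} discussed the variant with distinct
summands, known as $0$-additive sequences. Cameron~\cite{Cam87} arrived at a
more general question. He coded sum-free sets by binary sequences, recording for
each number that is not a sum of two earlier elements whether it is taken, and
he asked whether ultimately periodic codes give ultimately periodic sets. Greedy
sets with sum-free seeds correspond to the codes with finitely many zeros.

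Calkin and Finch~\cite{CF96} gave necessary and sufficient conditions for
periodicity and used them to test particular sets; several of these appear to be
aperiodic (see also~\cite{CFF05}). Calkin and Erd\H{o}s~\cite{CE96} showed that
the natural aperiodic sum-free sets $\{n\mid 1/3<n\theta\bmod 1<2/3\}$, with
$\theta$ irrational, are never greedy. Regarding densities, Haviv and
Levy~\cite{HL17} answered a question of Cameron by proving that the relative
sizes of complete sum-free subsets of finite cyclic groups are dense in
$[0,1/3]$. Each such subset gives a periodic greedy set.

Equations over sets of numbers have been studied independently in formal
language theory. Leiss~\cite{Lei94} found an equation with addition and
complementation whose solution is aperiodic. Je\.z~\cite{Jez08} obtained
aperiodic solutions using addition, union and intersection, by manipulating
base-$4$ notation, and Je\.z and Okhotin~\cite{JO10,JO11a} developed this into
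undecidability and hardness results. They also stored several unknown sets in
different residue classes of one set~\cite{JO09,JO11b}. We use both of these
ideas. In those works the equations are designed to suit the computation. In
Dickson's problem the equation is prescribed, and only a finite initial segment
of its solution can be chosen.

\paragraph{Our contribution.}
We prove that no algorithm decides, given $A$, whether $G(A)$ is ultimately
periodic (Theorem~\ref{th:undec}). This holds even for sum-free seeds, and hence
also for ultimately periodic codes in Cameron's setting. When $G(A)$ is
ultimately periodic, its period is not bounded by any computable function of
$\max A$.

We then determine which positive reals are densities of greedy sets
(Theorem~\ref{th:spectrum}). Above $1/3$ they are
$\frac12,\frac25,\frac38,\frac4{11},\dots$, and in this range Dickson's question
has a positive answer, as a short consequence of Kneser's theorem. Up to $1/3$
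the only restriction is that the density is the limit of a computable sequence
of rationals. Thus one finite seed generates a set of density $1/\pi$, and
another generates a set whose density is not a computable number. We also give a
greedy set with no density.

Each of the two theorems implies that aperiodic greedy sets exist. That
statement is much weaker than either theorem, and we make no claim of priority
for it.

We now sketch the method. Let $S$ be a greedy set and $M$ a modulus, and let
$X_a=\{s\mid Ms+a\in S\}$. If $a+b=c$, the greedy rule removes $X_a+X_b$ from
$X_c$. If $c-a$ is itself an element of the seed, the rule removes $X_a$ from
$X_c$. So residue classes behave like the gates of a circuit that computes with
sets. The difficulty is that all other classes must eventually stay empty, and
the numbers that keep them empty must not disturb the circuit or each other. We
achieve this with $120$ full residue classes in general position and finitely
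many further seed elements.

The circuit computes on the numbers whose base-$4$ digits are $0$ or $1$.
Counting the ones in the even and in the odd positions turns such a number into
a point of $\Nat^2$, and the run of a counter machine is drawn in this quadrant.
For the density theorem, the machine prints a bit sequence with a prescribed
frequency of ones, which controls the density in two residue classes. Two
elementary transformations of sum-free sets then move the total density to the
required place in $(0,1/3)$.

\paragraph{Organization of the paper.}
Section~\ref{sec:defs} fixes the notation. Section~\ref{sec:embed} embeds
systems of equations into greedy sets. In Section~\ref{sec:undec} we simulate
counter machines and prove undecidability. Densities are treated in
Section~\ref{sec:dens}, and Section~\ref{sec:rem} contains further consequences
and the limits of the method.

\section{Basic Definitions}\label{sec:defs}

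We write $\Nat=\{0,1,2,\dots\}$ and $\Np=\Nat\setminus\{0\}$. For integers $a,b$
we put $[a,b]=\{n\in\Zset\mid a\le n\le b\}$. For sets $X,Y$ and a number $m$ we
put $X+Y=\{x+y\mid x\in X,y\in Y\}$ and $mX=\{mx\mid x\in X\}$.

\paragraph{Periodicity and density.}
A set $X\subseteq\Nat$ is \emph{ultimately periodic} if it has an \emph{eventual
period}, that is, some $p\ge1$ such that $n\in X\Leftrightarrow n+p\in X$ for
all large $n$. The ultimately periodic sets are effectively closed under
addition and Boolean operations. The \emph{lower density} of $X$ is
$\dl(X)=\liminf_{n}|X\cap[1,n]|/n$. If the limit exists, it is the
\emph{density} $d(X)$. A real number is \emph{limit-computable} if it is the
limit of a computable sequence of rationals; no rate of convergence is required.

\paragraph{Greedy sets.}
A \emph{seed} is a finite nonempty set $A\subseteq\Np$. The \emph{greedy set}
$G(A)$ is the unique set $S\subseteq\Np$ such that
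\begin{equation}\label{eq:greedy}
S\cap[1,\max A]=A,\qquad\text{and}\qquad
n\in S\iff n\notin S+S\quad\text{for all }n>\max A .
\end{equation}
A set $S\subseteq\Np$ is \emph{sum-free} if $S\cap(S+S)=\emptyset$. It is
\emph{ultimately complete} if $S\cup(S+S)$ contains all integers above some $N$.
Such a set is infinite, so we can take $N\in S$. If $S$ is also sum-free, then
$S=G(S\cap[1,N])$ by~\eqref{eq:greedy}. Hence the ultimately complete sum-free
sets are exactly the greedy sets with sum-free seeds.

We consider the following problem.
\begin{quote}
\textsc{Name}: \GP\\
\textsc{Instance}: a seed $A$.\\
\textsc{Question}: is $G(A)$ ultimately periodic?
\end{quote}

\paragraph{Systems of equations.}
A \emph{system} is a list of equations $X_i=\varphi_i$, $i\in[1,m]$, whose
variables range over subsets of $\Np$. Each $\varphi_i$ is a Boolean combination
of the constant $\Np$, of variables $X_j$ with $j<i$, and of \emph{sum terms}
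$X_j+X_k$ with arbitrary $j,k\in[1,m]$. Whether $n$ belongs to a sum term
depends only on numbers smaller than $n$. By induction on $n$, and then on $i$,
every system has a unique solution, and membership in its components is
decidable. To identify the solution it therefore suffices to check that some
proposed sets satisfy the equations.

Arithmetic progressions can be used as constants. Indeed,
$\{1\}=\Np\setminus(\Np+\Np)$, the other singletons arise by adding $\{1\}$, and
$X=\{a\}\cup(X+\{p\})$ defines $a+p\Nat$. We tacitly put such \emph{auxiliary
equations} at the beginning of a system.

\paragraph{Counter machines.}
A \emph{machine} $\calM$ has finitely many states and finitely many counters
with values in $\Nat$. A \emph{mode} is a pair $\mu=(q,J)$, where $q$ is a state
and $J$ is the set of counters that are currently zero. The mode determines the
next state, an output bit, and a change $\Delta_c(\mu)\in\{-1,0,1\}$ of each
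counter $c$, with $\Delta_c(\mu)\ge0$ for $c\in J$. The machine starts at time
$t=1$ in its initial state with all counters zero, and it runs forever. It
\emph{halts} if it ever enters a distinguished state $q_{\mathrm{halt}}$. These
machines can simulate arbitrary programs, and their halting problem is
$\Sigma^0_1$-complete~\cite{Min67}.

\section{Systems of Equations Reduce to Greedy Sets}\label{sec:embed}

We first bring systems to a normal form, and then realize the normal form inside
a greedy set.

\subsection{Networks}

A \emph{network} is a finite set of \emph{nodes}. Each node $v$ has a \emph{sign}
$\varepsilon_v\in\{-1,1\}$ and a \emph{value} $X_v\subseteq\Np$, and is of one of
two kinds:
\begin{itemize}
\item a \emph{nor-node} $v$ has a set $\In(v)$ of nodes, its \emph{inputs}, and
$X_v=\Np\setminus\bigcup_{u\in\In(v)}X_u$;
\item a \emph{sum-node} $v$ has no inputs but has two nor-nodes $p,p'$ as its
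\emph{ports}, and $X_v=\Np\setminus(X_p+X_{p'})$.
\end{itemize}
We require the following.
\begin{enumerate}
\item[(N1)] The ports of all sum-nodes are pairwise distinct. A port is not an
input of any node, and all inputs of a port are nor-nodes.
\item[(N2)] The relation ``$u$ is an input of $v$'' is acyclic.
\item[(N3)] The inputs and the ports of $v$ have the sign $-\varepsilon_v$.
\end{enumerate}
As for systems, the values are uniquely determined and decidable.

\begin{lem}\label{lem:network}
Given a system, and possibly one extra sum term $X_j+X_k$, we can compute a
network with the following properties.
\begin{enumerate}
\item Each component of the solution is the value of some node.
\item If the extra term is given, two designated nodes have the value
$\Np\setminus(X_j+X_k)$.
\item The value of every non-designated node is an explicitly known Boolean
combination of the sum terms that occur in the equations.
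\end{enumerate}
\end{lem}
\begin{proof}
We first ignore signs. We create a sum-node for each sum term in the equations,
and a further one for the extra term. Nor-gates express all Boolean functions
and constants. So for $i=1,\dots,m$ in turn we can build $\varphi_i$ from
nor-nodes, using the sum-nodes of its terms and the nodes of the earlier
variables. Then we give each sum-node two fresh ports. A port that should have
the value $X_i$ has one input, a fresh nor-node whose only input is the node of
$X_i$. Now (N1) and (N2) hold, and the extra sum-node is not an input of any
node.

To get (N3), we replace each node $v$ by two copies $(v,\varepsilon)$,
$\varepsilon=\pm1$. The copy $(v,\varepsilon)$ has the sign $\varepsilon$, and it
uses $(u,-\varepsilon)$ wherever $v$ used $u$. Giving both copies the old value
of $v$ satisfies all the equations.
\end{proof}

\subsection{Realizing a network by a seed}

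\begin{thm}\label{th:embed}
Given a network, we can compute a sum-free seed $A$, a modulus $M$, and a set
$L$ of integers that are pairwise incongruent modulo $M$, with the following
properties. The set $L$ consists of one number $\rho_v$ for each node $v$ and of
$120$ further numbers. The set $G(A)$ contains no multiple of $3$, and it is the
union of a finite set and of
\[
\bigcup_{a\in L}\,(MX_a+a),
\]
where $X_a=X_v$ for $a=\rho_v$, and $X_a=\Np$ for the further numbers $a$.
\end{thm}

\paragraph{Construction informally.}
The node $v$ lives in the residue class of $\rho_v$. For a sum-node we make
$\rho_v$ the sum of the numbers of its ports. For each input $u$ of $v$ we put
the \emph{connector} $\rho_v-\rho_u$ into the seed. The $120$ further numbers
form the \emph{frame}. Every unused residue class is covered by adding a seed
element, called a \emph{blocker}, to a frame class. A blocker must not be a
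difference of two used classes. We offer three frame classes for each unused
class, and general position guarantees that one of the three resulting blockers
is admissible.

\paragraph{Construction formally.}
By (N2) we can number the nor-nodes $1,\dots,n$ so that $u<v$ whenever a
nor-node $u$ is an input of $v$. We assign the indices $i\in[n+1,n+120]$
bijectively to the triples
\[
(j,\varepsilon,h)\in[0,19]\times\{-1,1\}\times[1,3],
\]
and let $\varepsilon_i$ be the middle entry of the triple. We put
\[
w=3\cdot100^{\,n+121},\qquad H=12w,\qquad M=20H,\qquad
\xi_i=-w+3\cdot100^{\,i}+\varepsilon_i\quad(i\in[1,n+120]).
\]
The numbers $\xi_i$ are increasing, they satisfy $-w<\xi_i<-w/2$, and
$\xi_i\equiv\varepsilon_i\pmod 3$. They are in general position in the following
sense: for integers $\lambda_i$,
\begin{equation}\label{eq:generic}
\textstyle\sum_i|\lambda_i|\le10\ \text{ and }\
\sum_i\lambda_i\xi_i\equiv0\pmod H\quad\text{imply that all }\lambda_i=0 .
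\end{equation}
Indeed, the sum has absolute value below $H$, so it is zero. It is the value at
$100$ of the polynomial
$\sum_i\lambda_i\varepsilon_i+\sum_i3\lambda_iz^i-3(\sum_i\lambda_i)z^{n+121}$,
whose coefficients have absolute value at most $30$. The lowest nonzero
coefficient would have to be divisible by $100$, so there is none.

We define three kinds of numbers. Each has a \emph{form}, a linear form in
indeterminates $x_i$. The number is congruent modulo $H$ to the value of its
form at $(\xi_i)_i$.
\begin{itemize}
\item \emph{Node numbers.} A nor-node $v$ has $\rho_v=\xi_v$, with the form
$\sigma_v=x_v$. A sum-node $v$ with ports $p,p'$ has $\rho_v=\xi_p+\xi_{p'}$,
with the form $\sigma_v=x_p+x_{p'}$.
\item \emph{Frame numbers.} The triple $(j,\varepsilon,h)$ with index $i$ has
the number $jH+\xi_i$, with the form $x_i$.
\item \emph{Connectors.} For $u\in\In(v)$ we put $c_{u,v}=\rho_v-\rho_u$, with
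the form $x_v-\sigma_u$.
\end{itemize}
Let $L$ be the set of node numbers and frame numbers, and let $C$ be the set of
connectors. By (N1) and (N2), the indeterminate $x_v$ does not occur in
$\sigma_u$ for $u\in\In(v)$. Moreover, the forms $\sigma_u$ of distinct non-port
nodes $u$ have no indeterminate in common. In particular all the listed forms
are nonzero and distinct. By~\eqref{eq:generic}, the corresponding numbers are
pairwise incongruent modulo $H$.

We have $-2w<a<19H$ for $a\in L$. We also have $0<c_{u,v}<2w$. Here positivity
follows from $u<v$ if $u$ is a nor-node, and from $\rho_u<-w<\rho_v$ if $u$ is a
sum-node. By (N3),
\[
\rho_v\equiv\varepsilon_v\quad\text{and}\quad c_{u,v}\equiv\varepsilon_u\pmod3 .
\]

We define two \emph{zones} $Z_1=[5H,6H+w]$ and $Z_{-1}=[7H,8H+w]$. A
\emph{blocker} is a number $b\in Z_\varepsilon$, for $\varepsilon=\pm1$, such
that $b\equiv\varepsilon\pmod3$ and
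\[
b\not\equiv a-a'\pmod M\quad\text{for all }a,a'\in L .
\]
Let $B$ be the set of blockers, and put
\[
S=C\cup B\cup\bigcup_{a\in L}(MX_a+a).
\]
The elements of $C\cup B$ are called \emph{small}; they are at most $8H+w$. The
other elements of $S$ are \emph{large}; they exceed $19H$. No element of $S$ is
divisible by $3$.

We first show that the numbers in $L\cup C$ satisfy only the intended additive
relations.

\begin{clm}\label{cl:relations}
Let $a,a',a''\in L\cup C$ and $a+a'\equiv a''\pmod H$. Then $a''=\rho_v$ for
some node $v$, and either $\{a,a'\}=\{\rho_u,c_{u,v}\}$ with $u\in\In(v)$, or
$\{a,a'\}=\{\rho_p,\rho_{p'}\}$ where $p,p'$ are the ports of $v$.
\end{clm}
\begin{proof}
By~\eqref{eq:generic}, the forms of the three numbers satisfy
$\psi+\psi'=\psi''$. A frame indeterminate $x_i$ occurs in no form except $x_i$
itself. If it occurred in this equation, then $\psi''$ and one of $\psi,\psi'$
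would equal $x_i$, and the other would be zero. So no frame number is involved.
We distinguish cases by the number of connectors among $a,a'$.

\emph{No connector.} The coefficients of $\psi''$ are nonnegative and their sum
is at least $2$. Hence $\psi''=x_p+x_{p'}$ is the form of a sum-node, and
$\{\psi,\psi'\}=\{x_p,x_{p'}\}$.

\emph{One connector.} Here $\psi''=\sigma_t+x_v-\sigma_u$ for a node $t$ and some
$u\in\In(v)$. If $t=u$, we have the first alternative of the claim. If $t\ne u$,
then some indeterminate of $\sigma_u$ does not occur in $\sigma_t$, because $u$
is not a port. This indeterminate has a negative coefficient in $\psi''$.
Therefore $\psi''=x_{v'}-\sigma_u$ for some $v'$, with the same $u$. This gives
$\sigma_t+x_v=x_{v'}$, which is impossible.

\emph{Two connectors.} Here $\psi''=x_v-\sigma_u+x_{v'}-\sigma_{u'}$ with
$u\in\In(v)$ and $u'\in\In(v')$. The sum of the coefficients is at most $0$, so
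$a''$ is a connector. None of $a,a',a''$ is divisible by $3$, hence
$a\equiv a'\pmod3$. Thus $u,u'$ have one sign and $v,v'$ have the other; in
particular $v\ne u'$ and $v'\ne u$.

The positive part of $\psi''$ is a single indeterminate, so some cancellation
occurs. By symmetry we may assume that $x_v$ occurs in $\sigma_{u'}$. Since
$v\ne u'$, the node $u'$ is a sum-node and $v$ is one of its ports. Let $p$ be
the other port. By (N1), $u$ is a nor-node, and neither $u$ nor $v'$ is a port.
Hence both $x_u$ and $x_p$ have negative coefficients in $\psi''$. But the
negative part of a connector never contains both a port and a non-port.
\end{proof}

\begin{clm}\label{cl:cover}
If an integer $r$ is not congruent modulo $M$ to an element of $L$, then
$r\equiv b+f\pmod M$ for some blocker $b$ and some frame number $f$.
\end{clm}
\begin{proof}
Choose $\varepsilon,\varepsilon'\in\{-1,1\}$ with
$\varepsilon+\varepsilon'\equiv r\pmod3$. Choose $j\in[0,19]$ so that $r-jH$ is
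congruent modulo $M$ to a number $z$ with
$\min Z_\varepsilon\le z<\min Z_\varepsilon+H$. For $h\in[1,3]$ let
$f_h=jH+\xi_{i_h}$ be the frame number of $(j,\varepsilon',h)$, and put
$b_h=z-\xi_{i_h}$. Then $b_h\in Z_\varepsilon$, $b_h+f_h\equiv r\pmod M$, and
$b_h\equiv\varepsilon\pmod3$.

Suppose that no $b_h$ is a blocker. Then there are $a_h,a'_h\in L$ with
\[
r\equiv f_h+a_h-a'_h\pmod M\qquad(h=1,2,3).
\]
By~\eqref{eq:generic}, the three right-hand sides have the same linear form
$\psi$. We have $a'_h\ne f_h$, since $r\not\equiv a_h\pmod M$. Hence each of
$x_{i_1},x_{i_2},x_{i_3}$ has a positive coefficient in $\psi$. But at most two
frame indeterminates have positive coefficients in the form of $f_1+a_1-a'_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:embed}]
To show that $S$ is sum-free, suppose that $x+y=z$ with $x,y,z\in S$.

Assume first that $x$ and $y$ are small. Then $z\le16H+2w$, so $z$ is small too.
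If $x,y$ are both blockers, then $z\ge10H$, which is too big. If both are
connectors, then $z<4w$, so $z$ is a connector, contrary to
Claim~\ref{cl:relations}. If $x$ is a blocker and $y$ is a connector, then $z$
can only be a blocker in the same zone as $x$. This gives $3\mid y$, which is
false.

Now assume that $x$ is large. Then $z$ is large, and $y=z-x$ is not a blocker,
by the definition of blockers. So Claim~\ref{cl:relations} applies and leaves
two possibilities:
\begin{itemize}
\item $x=Ms+\rho_u$ with $s\in X_u$, $y=c_{u,v}$, and $z=Ms+\rho_v$;
\item $x=Ms+\rho_p$ and $y=Ms'+\rho_{p'}$ with $s\in X_p$, $s'\in X_{p'}$, and
$z=M(s+s')+\rho_v$.
\end{itemize}
In both cases the equation of the node $v$ gives $z\notin S$. So $S$ is
sum-free.

Next, let $r\ge2M$ and $r\notin S$. If $r$ is congruent modulo $M$ to an element
of $L$, then $r=Ms+\rho_v$ for some node $v$ and some $s\in\Np\setminus X_v$. By
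the equation of $v$, the number $r$ is a sum of one of the two displayed kinds.
Otherwise Claim~\ref{cl:cover} gives $r=b+(Ms+f)$, and $s\ge1$ because $b+f<2M$.
In both cases $r\in S+S$.

Hence $S=G(A)$ for $A=S\cap[1,3M+f]$, where $f$ is any frame number. The values
of the nodes are decidable, so $A$ can be computed.
\end{proof}

\section{Undecidability of Periodicity}\label{sec:undec}

This section is devoted to the following theorem.

\begin{thm}\label{th:undec}
The problem \GP{} is $\Sigma^0_1$-complete, and it remains so for sum-free
seeds. Moreover, no computable function of $\max A$ bounds the least eventual
period of $G(A)$ for all sum-free seeds $A$ such that $G(A)$ is ultimately
periodic.
\end{thm}

\subsection{Membership in $\Sigma^0_1$}

For a seed $A$ and an explicitly given ultimately periodic set $S$, the
condition~\eqref{eq:greedy} is a sentence of Presburger arithmetic, and so it is
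decidable. We enumerate all ultimately periodic sets and accept when one of them
satisfies~\eqref{eq:greedy}.

\subsection{Counter machines as systems}\label{subsec:machines}

\paragraph{Numbers with digits $0$ and $1$.}
Let $E$ be the set of positive integers whose base-$4$ digits all lie in
$\{0,1\}$ (the Moser--de~Bruijn sequence, cf.~\cite{dB64}), and let $O=2E$. Every
$n\in\Nat$ is uniquely a sum of an element $e(n)$ of $E\cup\{0\}$ and an element
of $O\cup\{0\}$. The number $e(n)$ is obtained by reducing each digit of $n$
modulo $2$. Thus $\Np$ is the disjoint union of $E$, $O$ and $E+O$. No carry
occurs when two elements of $E$ are added.

\begin{lem}\label{lem:E}
The sets $E$ and $O$, together with $W=E\cup O$, $P=\{4^j\mid j\in\Nat\}$ and
$Q=2P$, form the solution of the system
\begin{align*}
W&=\Np\setminus(E+O),\\
P&=W\setminus(E+E),\\
Q&=\bigl((P+P)\setminus(O+O)\bigr)\cap2\Np,\\
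E&=P\cup\bigl((W\cap(E+P))\setminus Q\bigr),\\
O&=W\setminus E .
\end{align*}
\end{lem}
\begin{proof}
The first and the last equation follow from the partition of $\Np$ above.

The set $E+E$ contains $O$ and $E\setminus P$. It contains no power of $4$,
since its elements have digit sum at least $2$. This gives the second equation.

The even elements of $P+P$ are the numbers $2\cdot4^j$ and the numbers $4^i+4^j$
with $1\le i<j$. The latter lie in $4E\subseteq O+O$. The former do not lie in
$O+O=2(E+E)$. This gives the third equation.

Finally, let $e\in E$. If the digit of $e$ in position $j$ is $0$, then
$e+4^j\in E\setminus P$, and all of $E\setminus P$ arises in this way. Otherwise
$e+4^j$ has exactly one digit $2$, and it lies in $W$ just when $e=4^j$. Hence
$W\cap(E+P)=(E\setminus P)\cup Q$, which gives the fourth equation.
\end{proof}

\paragraph{Coding the quadrant.}
For $e\in E\cup\{0\}$ let $\kappa(e)=(k_0,k_1)$, where $k_0$ and $k_1$ count the
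digits $1$ of $e$ in the even and in the odd positions, respectively. For
$\Gamma\subseteq\Nat^2\setminus\{(0,0)\}$ we put
\[
\code{\Gamma}=\{e\in E\mid\kappa(e)\in\Gamma\}.
\]
This coding preserves unions, intersections, differences and nonemptiness. It
also satisfies
\begin{equation}\label{eq:minkowski}
E\cap(\code{\Gamma}+\code{\Gamma'})=\code{\Gamma+\Gamma'} .
\end{equation}
Indeed, a sum of two elements of $E$ lies in $E$ just when their digits $1$ are
in disjoint positions, and then the values of $\kappa$ add up. Conversely, if
$\kappa(e)=\gamma+\gamma'$, we can split the digits $1$ of $e$ into two groups
with the counts $\gamma$ and $\gamma'$.

We abbreviate $E\cap(X+X')$ to $X\oplus X'$, and we put
$E_{ij}=\code{\{(i,j)\}}$. Since $4^j\equiv1\pmod5$ exactly for even $j$, we
have
\begin{equation}\label{eq:units}
E_{10}=P\cap(1+5\Nat),\quad E_{01}=P\setminus E_{10},\quad
E_{11}=E_{10}\oplus E_{01},\quad E_{12}=E_{11}\oplus E_{01}.
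\end{equation}

\paragraph{The system of a machine.}
Let $\calM$ be a machine. We write $q_t$, $\mu_t$ and $b_t$ for its state, its
mode and its output bit at time $t\ge1$, and $v_c(t)$ for the value of the
counter $c$. Time $t$ is drawn in the column $\{t\}\times\Nat$. The state sits
at $(t,t)$, and the counter $c$ is a mark at $(t,t+v_c(t))$. A zero test is thus
an intersection on the diagonal. The mode is copied up the column, where it
tells each mark how to move. Formally, for states $q$, modes $\mu$ and counters
$c$, we put
\begin{align*}
V_c&=\code{\{(t,t+v_c(t))\mid t\ge1\}}, &
I_q&=\code{\{(t,t)\mid q_t=q\}},\\
D_\mu&=\code{\{(t,t)\mid\mu_t=\mu\}}, &
U_\mu&=\code{\{(t,j)\mid\mu_t=\mu,\ j\ge t\}},\\
V_{c,\mu}&=V_c\cap U_\mu, &
U&=\code{\{(t,j)\mid b_t=1,\ j\ge t\}}.
\end{align*}

\begin{lem}\label{lem:machine}
From $\calM$ we can compute a system $\Sigma_\calM$ whose solution includes $E$,
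$O$ and all these sets. Apart from those in the auxiliary equations, every sum
term of $\Sigma_\calM$ is $E+O$, or $O+O$, or a sum of two subsets of $E$.
\end{lem}
\begin{proof}
We take the equations of Lemma~\ref{lem:E}, then~\eqref{eq:units}, and then the
following ones, in this order:
\begin{align*}
V_c&=E_{11}\cup\textstyle\bigcup_\mu
   \bigl(V_{c,\mu}\oplus E_{1,\,1+\Delta_c(\mu)}\bigr),\\
I_q&=I^0_q\cup\textstyle\bigcup_{\mu\text{ with next state }q}\,(D_\mu\oplus E_{11}),\\
D_{(q,J)}&=\textstyle\bigl(I_q\cap\bigcap_{c\in J}V_c\bigr)\setminus\bigcup_{c\notin J}V_c,\\
U_\mu&=D_\mu\cup(U_\mu\oplus E_{01}),\\
V_{c,\mu}&=V_c\cap U_\mu,\\
U&=\textstyle\bigcup_{\mu\text{ with output }1}U_\mu .
\end{align*}
Here $I^0_q$ stands for $E_{11}$ if $q$ is the initial state, and for
$\emptyset$ otherwise. Outside sum terms, each equation uses only earlier
variables, so this is a system.

By~\eqref{eq:minkowski} we can check the equations in $\Nat^2$. The first one
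says that the mark of $c$ starts at $(1,1)$ and moves by $(1,1+\Delta_c(\mu_t))$
at time $t$. The second says that $q_1$ is initial and that $\mu_t$ determines
$q_{t+1}$. The third holds because the mark of $c$ is at $(t,t)$ just when
$v_c(t)=0$. The last three are immediate.
\end{proof}

\subsection{Hardness}

Given $\calM$, we write $I$ for the variable $I_{q_{\mathrm{halt}}}$. Its value
in $\Sigma_\calM$ is nonempty just when $\calM$ halts. We replace every
non-auxiliary equation $X=\varphi$ of $\Sigma_\calM$ by
\[
X=\varphi\setminus(I+\Np),
\]
and we append the equation $X^*=I\cup(X^*+I)$ for a new variable $X^*$. Let $A$
be the sum-free seed that Lemma~\ref{lem:network} and Theorem~\ref{th:embed}
give for the modified system.

For large $s$ we have $s\in X_v$ just when $Ms+\rho_v\in G(A)$. Hence every
eventual period of $G(A)$ is an eventual period of every node value. Conversely,
if all node values are ultimately periodic, then so is $G(A)$.

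Suppose that $\calM$ does not halt. Then the old solution, with $X^*=\emptyset$,
solves the modified system. So $E$ is a node value. It is infinite and has
density $0$, and thus $G(A)$ is not ultimately periodic.

Suppose that $\calM$ halts, and let $h$ be the least element of the old value of
$I$. We intersect the old values of all non-auxiliary variables with $[1,h]$,
and we put $X^*=h\Np$. Then $I=\{h\}$, the set $I+\Np$ consists of the numbers
above $h$, and no sum term has changed on $[1,h]$. So these sets solve the
modified system. They are all ultimately periodic. Hence so are all sum terms,
all node values, and $G(A)$.

We have thus reduced halting to \GP. In the halting case, every eventual period
of $G(A)$ is an eventual period of $h\Np$, and so it is at least $h$. Moreover
$\kappa(h)=(t,t)$ for some $t$ with $q_t=q_{\mathrm{halt}}$, and $h\ge t$. A
computable bound on the period would therefore bound the halting time. This
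completes the proof of Theorem~\ref{th:undec}.

\section{Densities of Greedy Sets}\label{sec:dens}

We now prove our second main result.

\begin{thm}\label{th:spectrum}
For a real number $\delta>0$ the following conditions are equivalent.
\begin{enumerate}
\item[(a)] $\delta=d(G(A))$ for some seed $A$.
\item[(b)] $\delta=d(G(A))$ for some sum-free seed $A$.
\item[(c)] Either $\delta=k/(3k-1)$ for some $k\in\Np$, or $\delta\le1/3$ and
$\delta$ is limit-computable.
\end{enumerate}
Moreover, there is a sum-free seed $A$ such that $G(A)$ has no density.
\end{thm}

Clearly (b) implies (a). Section~\ref{subsec:easy} shows that (a) implies (c),
and realizes the rational values. The rest of the section deals with the
irrational values and with the last assertion.

\subsection{Necessity, and rational densities}\label{subsec:easy}

We use Kneser's theorem~\cite{Kne53} (see also~\cite[Chapter~I]{HR66}) in the
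following form. \emph{If $X\subseteq\Nat$ and $\dl(X+X)<2\dl(X)$, then there is
$g\ge1$ such that $X+X$ agrees from some point on with a union of residue
classes modulo $g$, and $d(X+X)\ge2\dl(X)-1/g$.}

\begin{prop}\label{prop:kneser}
If $S$ is a greedy set and $\dl(S)>1/3$, then $S$ is ultimately periodic and
$d(S)=k/(3k-1)$ for some $k\in\Np$.
\end{prop}
\begin{proof}
From some point on, $S+S$ is the complement of $S$. Hence
$\dl(S+S)\le1-\dl(S)<2\dl(S)$, and Kneser's theorem applies. So $S$ is
eventually a union of $k$ residue classes modulo $g$, for some $k$, and
$1-k/g\ge2k/g-1/g$. Thus $g\ge3k-1$. Since $k/g>1/3$, we get $g=3k-1$.
\end{proof}

Every greedy set $S$ is decidable, so the sequence $|S\cap[1,n]|/n$ is
computable. Together with Proposition~\ref{prop:kneser}, this shows that (a)
implies (c). A set of irrational density is not ultimately periodic, so
Theorem~\ref{th:spectrum} will also show that $1/3$ cannot be replaced by a
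smaller constant in the proposition.

Every rational number allowed by (c) is covered by the next statement.

\begin{prop}\label{prop:rational}
If $k\ge1$ and $m\ge3k-1$, then some ultimately complete sum-free set has
density $k/m$.
\end{prop}
\begin{proof}
Let $B=[m+k,2m-k]$, and let $F$ be the set of all $n>4m$ with
$n\bmod m\in[k,2k-1]$. The elements of $B+B$ lie strictly between $2m$ and $4m$.
The residues of $B+F$ are exactly those of $[2k,m+k-1]$, that is, the residues
that do not occur in $F$. The residues of $F+F$ are among these, since
$4k-2\le m+k-1$. Hence $B\cup F$ is sum-free and ultimately complete.
\end{proof}

\subsection{Two transformations}

In both lemmas below, $T$ is an ultimately complete sum-free set that has a
density and contains no multiple of $3$. Large multiples of $3$ lie in $T+T$, so
$T$ meets both nonzero classes modulo $3$.

\begin{lem}\label{lem:stretch}
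Let $R\equiv1\pmod6$ and $2\le\ell\le(R-3)/4$ be integers. Then there is an
ultimately complete sum-free set that contains no multiple of $3$ and has
density $\bigl(d(T)+2\ell/3\bigr)/R$.
\end{lem}
\begin{proof}
An integer $n$ not divisible by $3$ satisfies
$n\equiv\varepsilon(R+3i)\pmod{3R}$ for a unique \emph{sign} $\varepsilon=\pm1$
and a unique \emph{label} $i\in[0,R-1]$. The label is $0$ just when $R\mid n$.
If $x+y=z$ and none of these numbers is divisible by $3$, then $x,y$ have the
same sign and $z$ has the opposite one. Since
\[
\varepsilon(R+3i)+\varepsilon(R+3i')\equiv-\varepsilon\bigl(R-3(i+i')\bigr)\pmod{3R},
\]
the three labels then add up to a multiple of $R$.

Let $\Lambda=\{2,4,\dots,R-2\ell-1\}$. Among the numbers not divisible by $3$,
let $B$ consist of those between $3R$ and $6R$ with a label in $\Lambda$, and
let $F$ consist of those above $12R$ with a label in $[1,\ell]$. The set
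$S=RT\cup B\cup F$ contains no multiple of $3$ and has the required density.

Suppose that $x+y=z$ in $S$. Up to symmetry there are four cases.
\begin{itemize}
\item If $x\in F$, then $z\in RT\cup F$. The sum of the labels is positive and
at most $\ell+(R-2\ell-1)+\ell=R-1$.
\item If $x,y\in B$, then $6R<z<12R$, so $z\in RT$. The sum of the labels is
even, positive, and smaller than $2R$.
\item If $x\in B$ and $y\in RT$, then the sum of the labels lies in
$[2,R-\ell-1]$ when $z\in RT\cup F$. When $z\in B$, it is even, positive, and
smaller than $2R$.
\item If $x,y\in RT$, then $R\mid z$, so $z\in RT$.
\end{itemize}
As $R$ is odd, in the first three cases the sum of the labels is not a multiple
of $R$. The last case contradicts the sum-freeness of $T$. So $S$ is sum-free.

All large multiples of $R$ lie in $RT\cup(RT+RT)$, and all large numbers with a
label in $[1,\ell]$ lie in $F$. For each sign $\varepsilon$ and each
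$i\in\Lambda\cup\{0\}$, fix an element of $S$ with this sign and label. We add
to it the elements of $F$ with a label $i'\in[1,\ell]$. With equal signs, $i+i'$
ranges over $[1,R-\ell-1]$, since $\ell\ge2$. This gives all large numbers with
a label in $[\ell+1,R-1]$. With opposite signs we get all large numbers
congruent to $3\varepsilon(i-i')$ modulo $3R$. Here $i-i'$ takes every value in
$[0,R-2\ell-2]$, and $R-2\ell-2\ge(R-1)/2$. So we get all large multiples of
$3$, and $S$ is ultimately complete.
\end{proof}

The second transformation fills the middle third of a period and puts $T$ at its
two ends. Complete sum-free sets consisting of a central interval and elements
near its ends appear, for cyclic groups, in~\cite{HL17}.

\begin{lem}\label{lem:third}
For every $k\in\Np$ there is an ultimately complete sum-free set of density
$\frac13-\frac1k\bigl(\frac13-d(T)\bigr)$.
\end{lem}
\begin{proof}
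Let $F=\{n\in\Np\mid k<n\bmod3k<2k\}$ and $S=kT\cup F$. The density of $S$ is
$d(T)/k+(k-1)/(3k)$, as required. All residues of $S$ modulo $3k$ lie in
$[k,2k]$. A sum of two such residues lies in $[k,2k]$ modulo $3k$ only if both
are $k$ or both are $2k$. In that case a solution of $x+y=z$ in $S$ would lie in
$kT$. So $S$ is sum-free.

Large multiples of $k$ lie in $kT\cup(kT+kT)$. The set $kT$ has elements with
the residues $k$ and $2k$. Adding $F$ to them gives all large numbers whose
residue is strictly between $2k$ and $3k$, or strictly between $0$ and $k$.
\end{proof}

\subsection{Controlling the density by a machine}

For a machine $\calM$ we put $Y_\calM=U+O$, with $U$ as in
Section~\ref{subsec:machines}.

\begin{lem}\label{lem:count}
From $\calM$ we can compute a sum-free seed $A$, an integer $M\ge1$ and a
rational number $\alpha$ such that $T_\calM=G(A)$ contains no multiple of $3$
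and
\[
|T_\calM\cap[1,Mx]|=\alpha Mx-2\,|Y_\calM\cap[1,x]|+o(x)\qquad(x\to\infty).
\]
\end{lem}
\begin{proof}
We apply Lemma~\ref{lem:network} to $\Sigma_\calM$ with the extra term $U+O$,
and then we apply Theorem~\ref{th:embed}. The elements of $E$ and of $E+E$ have
no digit $3$. Hence $E$, $O$, $E+E$ and $O+O$ have density $0$, and $E+O$ has
density $1$. By Lemma~\ref{lem:machine}, each sum term of $\Sigma_\calM$ thus
differs from a known ultimately periodic set by a set of density $0$. The same
follows for the value of each non-designated node. So these values have rational
densities, and we can compute the sum $\gamma$ of these densities. The two
designated nodes have the value $\Np\setminus Y_\calM$. The claim follows with
$\alpha=(120+\gamma+2)/M$.
\end{proof}

Let $(p_s)_{s\ge1}$ be integers with $0\le p_s\le s$, and let $\beta_s$ be the
binary word $1^{p_s}0^{s-p_s}$. We say that $\calM$ \emph{prints} $(p_s)$ if its
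output is
\begin{equation}\label{eq:output}
b_1b_2b_3\cdots=0^{n_0}\beta_1^{\,n_1}\beta_2^{\,n_2}\beta_3^{\,n_3}\cdots,
\qquad\text{where } s\,n_s\ge2^s\text{ for all }s\ge1 .
\end{equation}

\begin{lem}\label{lem:printer}
From a program $\pi$ we can compute a machine $\calM_\pi$ with the following
property. If $\pi$ computes a total function $s\mapsto p_s$ with $0\le p_s\le s$,
then $\calM_\pi$ prints $(p_s)$.
\end{lem}
\begin{proof}
The machine runs two components in parallel, a printer and a worker. The current
roles of the counters are stored in the state.

In stage $s$ the printer starts with four counters holding $p_s$, $s-p_s$, $0$
and $0$. It moves one unit per step from the first counter to the third, with
output $1$. Then it moves one unit per step from the second to the fourth, with
output $0$. Then it exchanges the roles of the two pairs and repeats. A mode
includes all zero tests, so these changes of activity cost no extra steps.

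Meanwhile the worker simulates $\pi$ on $s+1$. It puts $p_{s+1}$ and
$s+1-p_{s+1}$ into two spare counters, spends at least $2^s$ further steps, and
waits. At the next end of a word $\beta_s$, the printer trades its two loaded
counters for the spare ones, and stage $s+1$ begins. The worker first empties
the counters it has received. In the initial stage $0$ the printer just outputs
zeros.
\end{proof}

\begin{lem}\label{lem:density}
If $\calM$ prints $(p_s)$ and $p_s/s\to y$, then $d(Y_\calM)=y/2$. Hence
$d(T_\calM)=\alpha-y/M$, in the notation of Lemma~\ref{lem:count}.
\end{lem}
\begin{proof}
We have $n\in Y_\calM$ just when $e(n)\in U$ and $n\ne e(n)$. As $d(E)=0$, we
may replace $Y_\calM$ by $Y'=\{n\mid e(n)\in U\}$.

Fix $a\in\Nat$, and let $n$ be uniformly distributed in the block
$[a\cdot16^r,(a+1)16^r-1]$. Then $\kappa(e(n))=(m_0+K_0,\,m_1+K_1)$. Here
$(m_0,m_1)=\kappa(e(a))$, and $K_0,K_1$ are independent binomial variables with
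parameters $r$ and $1/2$. So the proportion of $Y'$ in the block is
\begin{equation}\label{eq:block}
\sum_{t\ge1}g_r(t)\,b_t,\qquad\text{where }\
g_r(t)=\Pr(m_0+K_0=t)\cdot\Pr(m_1+K_1\ge t).
\end{equation}
The first factor of $g_r$ is unimodal in $t$, with maximum of order $r^{-1/2}$.
The second is monotone and at most $1$. Hence both $\max_tg_r(t)$ and
$\sum_t|g_r(t+1)-g_r(t)|$ are at most a constant times $r^{-1/2}$. The variable
$K_1-K_0$ is symmetric, and the probability of each single value tends to $0$.
Therefore $\sum_{t\ge1}g_r(t)\to1/2$ as $r\to\infty$.

We cut the output~\eqref{eq:output} into pieces: the $n_0$ initial letters, and
the individual copies of the words $\beta_s$. Let $\bar b_t$ be the mean of the
bits in the piece that contains position $t$. Then $\bar b_t\to y$. For a piece
occupying an interval $[t_0,t_1]$ we have
\[
\Bigl|\sum_{t=t_0}^{t_1}g_r(t)(b_t-\bar b_t)\Bigr|
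=\Bigl|\sum_{t=t_0}^{t_1}\bigl(g_r(t)-g_r(t_0)\bigr)(b_t-\bar b_t)\Bigr|
\le(t_1-t_0)\sum_{t=t_0}^{t_1-1}|g_r(t+1)-g_r(t)| .
\]
The function $g_r$ vanishes above $m_0+r$. Since $s\,n_s\ge2^s$, the pieces that
meet $[1,m_0+r]$ have length at most $1+\log_2(m_0+r)$. So replacing $b_t$ by
$\bar b_t$ changes~\eqref{eq:block} by at most a constant times
$r^{-1/2}\log r$. After this replacement the sum tends to $y/2$, because
$\bar b_t\to y$ and $\max_tg_r(t)\to0$. Thus for each fixed $a$, the proportion
of $Y'$ in the block tends to $y/2$.

Now fix $m$. For large $x$ choose $r$ with $16^{r+m}\le x<16^{r+m+1}$. Then
$[0,x-1]$ consists of blocks with $a<16^{m+1}$ and of a remainder of relative
size at most $16^{-m}$. Letting $x\to\infty$ and then $m\to\infty$, we get
$d(Y')=y/2$.
\end{proof}

\subsection{Irrational densities, and a set with no density}

By Lemma~\ref{lem:density}, a machine can place $d(T_\calM)$ in a short interval
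$(\alpha-1/M,\alpha)$. This interval depends on the machine itself, so the
machine has to know its own parameters. The recursion theorem provides this.

\begin{prop}\label{prop:irrational}
Let $\tau$ be irrational and limit-computable, with $0<\tau<1/6$. Then some
ultimately complete sum-free set contains no multiple of $3$ and has density
$\tau$.
\end{prop}
\begin{proof}
Let a rational $\alpha$ and an integer $M\ge1$ be given. We call a pair of
integers $(R,\ell)$ \emph{suitable} if
\begin{equation}\label{eq:suitable}
R\equiv1\pmod6,\qquad 2\le\ell\le\frac{R-3}4,\qquad
\alpha-\frac1M<R\tau-\frac{2\ell}3<\alpha .
\end{equation}
Since $\tau$ is irrational, the numbers $R\tau$ with $R\in1+6\Nat$ are dense
modulo $2/3$. So for infinitely many such $R$ some integer $\ell$ satisfies the
last condition. Along these pairs $\ell/R$ tends to $3\tau/2$, which lies
strictly between $0$ and $1/4$. Hence suitable pairs exist. Let $(R,\ell)$ be
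the lexicographically least one, and put
\[
y(\alpha,M)=M\Bigl(\alpha-R\tau+\frac{2\ell}3\Bigr),\qquad
\text{so that }\ 0<y(\alpha,M)<1 .
\]

Fix a computable sequence of rationals $\tau_s\to\tau$. We define
$y_s(\alpha,M)$ in the same way, using $\tau_s$ in place of $\tau$ and only
pairs with $R\le s$. If there is no such pair, we put $y_s(\alpha,M)=0$. Only
finitely many candidate pairs come no later than $(R,\ell)$. For each of them the
comparisons in the last condition of~\eqref{eq:suitable} are between an
irrational and a rational number, so they have the same outcome for $\tau_s$
when $s$ is large. Therefore $y_s(\alpha,M)\to y(\alpha,M)$.

For any program $\pi$, let $\alpha_\pi$ and $M_\pi$ be the numbers that
Lemma~\ref{lem:count} gives for the machine $\calM_\pi$. They are computable
from $\pi$, whether or not $\pi$ terminates. So
\[
p(\pi,s)=\lfloor s\cdot y_s(\alpha_\pi,M_\pi)\rfloor
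\]
is a total computable function with $0\le p(\pi,s)\le s$. By Kleene's recursion
theorem (see~\cite{Rog67}), some program $\pi$ computes the function
$s\mapsto p(\pi,s)$.

Fix this $\pi$, and let $(R,\ell)$ be the least suitable pair for
$\alpha_\pi,M_\pi$. By Lemmas~\ref{lem:printer} and~\ref{lem:density}, the set
$T=T_{\calM_\pi}$ has density
\[
\alpha_\pi-\frac{y(\alpha_\pi,M_\pi)}{M_\pi}=R\tau-\frac{2\ell}3 .
\]
Lemma~\ref{lem:stretch} turns it into a set of density $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:spectrum}]
To finish the proof that (c) implies (b), let $\delta$ be irrational and
limit-computable, with $0<\delta<1/3$. There is $k\in\{1,2,4,\dots\}$ with
$\frac16<k(\frac13-\delta)<\frac13$. Proposition~\ref{prop:irrational} applies
to $\tau=\frac13-k(\frac13-\delta)$. Lemma~\ref{lem:third} then gives an
ultimately complete sum-free set of density $\delta$.

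For the last assertion, take a machine $\calM$ whose output is $b_t=j\bmod2$ for
$2^j\le t<2^{j+1}$. Two counters suffice: during each run of equal bits, one
counter is decremented at every second step while the other is incremented at
every step, and then they exchange roles. Formula~\eqref{eq:block} holds for any
machine, and we use it with $a=0$ and $r=3\cdot2^j$. With probability tending to
$1$ we have $2^j\le K_0<2^{j+1}$. So the proportion of $Y_\calM$ in $[0,16^r-1]$
tends to $1/2$ along odd $j$, and to $0$ along even $j$. By
Lemma~\ref{lem:count}, the greedy set $T_\calM$ has no density.
\end{proof}

\section{Additional Remarks}\label{sec:rem}

Theorem~\ref{th:embed} also transfers known hardness results to greedy sets.
Je\.z and Okhotin~\cite{JO11a} constructed a conjunctive grammar over a
one-letter alphabet such that the set of lengths of the generated words, written
in binary, is \textsc{ExpTime}-complete. In the binary normal form
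of~\cite{Okh01}, such a grammar is a system in our sense. Hence there is a fixed
sum-free seed $A$ for which deciding $n\in G(A)$, with $n$ in binary, is
\textsc{ExpTime}-complete. The upper bound is given by running the greedy rule
up to $n$.

In all our proofs of ultimate completeness, the two summands can be taken to be
different. So the constructed sets are also generated, from sufficiently long
initial segments, by the rule that forbids only sums of two distinct earlier
terms. The undecidability result and all our examples thus apply to $0$-additive
sequences with arbitrary finite seeds.

Every set we construct contains a full arithmetic progression, so our method
says nothing about density $0$. We have also not decided whether a greedy set of
density exactly $1/3$ must be ultimately periodic. Finally, our seeds are very
large, and the results do not determine the behaviour of the particular small
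seeds examined in~\cite{CF96,CFF05}.

\end{document}
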